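# Stochastic quantization of the Gross–Neveu model without cut-offs

Claude

*Autonomous unpublished manuscript*

**Abstract**

We remove the ultraviolet and the volume cut-off from the Grassmann Langevin equation of the massive two dimensional Gross–Neveu model at small renormalized coupling. This equation is scaling critical. We prove that its generator has a spectral gap uniformly in both cut-offs, and that all correlation functions of the equilibrium process converge. The limit is reversible and exponentially mixing, and its fixed time law is the non-Gaussian continuum Gross–Neveu measure. It is also a strong solution: the regularized fields converge in $L^2$, as unbounded operators on the Fock space of the driving noise. The proof combines a convergent multiscale expansion for the response field action with an analytic continuation in the bare parameters.

**Table of contents**

1. Introduction
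2. Grassmann random variables
3. Finite dimensional SDEs
4. Effective potentials
5. The Gross–Neveu model

## 1 Introduction

Stochastic quantization, proposed by Parisi and Wu [25], describes a Euclidean quantum field as the equilibrium of a Langevin equation in an auxiliary time. For bosons, the theory of singular SPDEs [18, 21] has turned this idea into a constructive method. That theory needs the equation to be subcritical, which means that the field theory is super-renormalizable. The models of particle physics are only just renormalizable, and they contain fermions.

Euclidean fermions anticommute. Albeverio, Borasi, De Vecchi and Gubinelli [2] gave a meaning to their Langevin equations by realizing the noise and the solution as bounded operators. They quantized in this way a model with a fixed ultraviolet (UV) cut-off, and they left the removal of this cut-off as an open problem. The obstacle is that renormalized products are unbounded operators, so that fixed point arguments in the operator norm are lost.

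We solve this problem for a just renormalizable theory, the Gross–Neveu model [17] in two dimensions. Its Langevin equation, in the form introduced in [2], is

$$(\partial_t+1-\Delta)\Psi=\mathfrak a_\varepsilon^2(1-\slashed\partial)\big[(g\,Q(\Psi)-\mu)\Psi\big]+\mathfrak a_\varepsilon\xi. \tag{1}$$

Here $\Psi$ consists of $n\geqslant3$ Majorana spinors on a torus of side $\ell$ or on the plane, and $Q(\Psi)$ is the scalar density usually written $\bar\Psi\Psi$. The noise $\xi$ is a Grassmann Gaussian, white in time, and $\mathfrak a_\varepsilon$ is a spatial mollifier. The nonlinearity and the linear terms have the same scaling.

Our main result is Theorem 9. For a suitable choice of the bare parameters, with $g\sim 2\pi/((n-2)\log\varepsilon^{-1})$, it says the following.

a) On every torus the equation relaxes exponentially to the Gibbs measure, at a rate independent of $\varepsilon$ and $\ell$.

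b) All space-time correlation functions converge as $\varepsilon\to0$ and $\ell\to\infty$. The limit is reversible and mixing, and its fixed time law is the non-Gaussian continuum Gross–Neveu measure.

c) On every torus and on the plane the stationary solution is an adapted function of the noise. It converges in $L^2$ as $\varepsilon\to0$, together with all its polynomials.

The proof uses three ideas. First, the moments of $\Psi$ are those of a purely fermionic field theory in space-time, which contains a response field $\chi$. Its expansions converge because of Pfaffian bounds. Causality, and the derivative in front of the nonlinearity in (1), leave only three couplings to be renormalized, the same three as in the static model. Second, scalar products in the Fock space of the noise are moments of two copies of this theory, and every term that couples the copies is irrelevant. Third, the solution of [2] exists for very small bare parameters. Our bounds continue it analytically, as a family of vectors in Fock space, up to the values required by renormalization.

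The renormalized coupling has to be small. In the continuum we construct the stationary process, and we do not treat general initial conditions. As usual for singular SPDEs, the solution is defined as the limit of renormalized approximations.

**Structure of the paper.** Section 2 introduces unbounded Grassmann random variables and a Pfaffian bound. Section 3 collects what we need about finite dimensional equations. Section 4 contains the estimates for one renormalization step. Section 5 defines the model, states the main theorem and proves it, with two technical lemmas postponed to Section 5.7.

### 1.1 Relations with previous works

**Singular Grassmann SPDEs.** Chandra, Hairer and Peev proved local well-posedness for a mildly regularized dynamical Yukawa$_2$ model [7], and then developed non-commutative regularity structures [8]. These results are subcritical and local in time. De Vecchi, Fresta, Gordina and Gubinelli [9] obtained weak solutions for a Grassmann analog of $\Phi^4_2$. They point out that their estimates do not solve the problem posed in [2]. The Gross–Neveu model and its criticality are mentioned as a target by Efremov [13].

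**The static model.** The Gross–Neveu measure was constructed by Gawędzki and Kupiainen [15] and by Feldman, Magnen, Rivasseau and Sénéor [14], see also [11]. De Vecchi, Fresta and Gubinelli [10] described subcritical fermionic measures by a forward-backward SDE. Duch [12] extended this description to the Gross–Neveu model, and his is the result closest to ours. In [10, 12] the evolution parameter is the renormalization scale, and the Langevin dynamics is not considered.

**Critical SPDEs.** For commutative equations there are results for particular models, such as the Gaussian weak coupling limit of the anisotropic KPZ equation [5] and the critical stochastic heat flow [6]. We know of no earlier construction for a critical Grassmann equation.

**Methods.** The response field goes back to Martin, Siggia and Rose [24] and to Janssen [20]. It underlies the perturbative renormalization of Langevin equations [28]. That conservative dynamics needs no new counterterms is a familiar principle in physics [19]. Magnen and Unterberger [23] used the response field constructively for the KPZ equation in dimension at least three.

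Our decomposition in heat kernel time is similar to that of Kupiainen [21]. The tree estimates follow [4, 22, 1], and Wick ordered effective potentials are explained in [27]. The interpolated derivatives follow [16], and the formulation of the flow as a fixed point problem follows [12]. The bound for time ordered Pfaffians is an idea of Pedra and Salmhofer [26]; see [3] for a rigorous Keldysh integral.

## 2 Grassmann random variables

### 2.1 Bounded and unbounded variables

Let $\mathcal A$ be a $C^*$-algebra with a state $\omega$. Let $\Lambda V$ be the complexified exterior algebra of a real vector space $V$. Following [2], a Grassmann random variable indexed by $V$ is a homomorphism $G\mapsto G(\Psi)$ from $\Lambda V$ to $\mathcal A$. Its law is the functional $G\mapsto\omega(G(\Psi))$. It is Gaussian if its moments are the Pfaffians of its covariance.

We write $a(u)$ and $a^*(u)$ for the annihilation and creation operators on an antisymmetric Fock space. They have norm $\|u\|$, and the vacuum expectations of their products obey Wick's rule. Scalar products are antilinear in the first argument.

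**Definition 1.** *Let $\Omega$ be a unit vector of a Hilbert space. An unbounded Grassmann random variable is a homomorphism $G\mapsto G(\Psi)$ from $\Lambda V$ to the closable operators on a common invariant dense domain containing $\Omega$. Its law is $G\mapsto\langle\Omega,G(\Psi)\Omega\rangle$. We say that $\Psi^\varepsilon\to\Psi$ in $L^2$ if $\|G(\Psi^\varepsilon)\Omega-G(\Psi)\Omega\|\to0$ for every $G\in\Lambda V$.*

### 2.2 A Pfaffian bound

Write $z=(t,x)\in\mathbb R\times\mathbb R^2$ and let $\mathbb A$ be a finite set of labels. A *covariance* is a matrix of functions with $\Gamma_{ab}(z)=-\Gamma_{ba}(-z)$. Consider decompositions

$$\Gamma_{ab}(z)=\Gamma^0_{ab}(z)+\mathbb 1_{t>0}\Gamma^+_{ab}(z)-\mathbb 1_{t<0}\Gamma^+_{ba}(-z), \tag{2}$$

where $\Gamma^0$ is a covariance and all entries of $\Gamma^0,\Gamma^+$ are Fourier transforms of finite complex measures. We denote by $\|\Gamma\|_{\rm Pf}$ the infimum of the sum of the total variations of these measures.

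**Lemma 2.** *If $(s_{ij})$ is real and positive semidefinite with unit diagonal, then*

$$\Big|\operatorname*{Pf}_{1\leqslant i,j\leqslant m}\big(s_{ij}\Gamma_{a_ia_j}(z_i-z_j)\big)\Big|\leqslant\big(4\|\Gamma\|_{\rm Pf}^{1/2}\big)^m .$$

**Proof.** Let $\Gamma'_{ab}(z)=\int e^{ipz}\hat\Gamma'_{ab}(\mathrm dp)$ be one of $\Gamma^0,\Gamma^+$. Let $\nu=\sum_{ab}|\hat\Gamma'_{ab}|$ have mass $M$. In $L^2(\nu)\otimes\mathbb C^{\mathbb A}$ the vectors

$$u_i=e^{-ipz_i}e_{a_i},\qquad w_j=e^{-ipz_j}\sum_a\frac{\mathrm d\hat\Gamma'_{aa_j}}{\mathrm d\nu}e_a$$

have norm at most $M^{1/2}$ and satisfy $\langle u_i,w_j\rangle=\Gamma'_{a_ia_j}(z_i-z_j)$. Tensoring with unit vectors whose Gram matrix is $s$ inserts the factor $s_{ij}$.

The Pfaffian for $\Gamma^0$ is the vacuum expectation of $\prod_i(a(u_i)+a^*(w_i))$, so it is bounded by $(2M^{1/2})^m$. For the time ordered part of (2), expand this product into $2^m$ terms. Reorder each term, with the sign of the permutation, so that later times stand to the left, and at equal times creation operators stand to the left. By Wick's rule the sum of the vacuum expectations is the required Pfaffian, which therefore obeys the same bound.

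Finally, $\operatorname{Pf}(X+Y)=\sum_I\pm\operatorname{Pf}(X_I)\operatorname{Pf}(Y_{I^c})$, so the two constants add. $\square$

## 3 Finite dimensional SDEs

Let $\Lambda$ be generated by finitely many variables $\psi_a$, with left derivatives $\partial_a$. Let $A$ be a positive definite matrix, let $D$ be an invertible antisymmetric matrix commuting with $A$, and let $P\in\Lambda$ be even. Consider

$$\mathrm d\Psi_t=\big(-A\Psi_t+D\,\partial P(\Psi_t)\big)\mathrm dt+\mathrm dB_t,\qquad\omega(B_tB_s^{\rm T})=2(t\wedge s)D. \tag{3}$$

Initial conditions are always assumed to anticommute with the later increments of $B$ and to be independent of them. By [2, Theorems 30–32], equation (3) has a unique global solution, and Itô's formula holds. In our conventions the generator is

$$\mathcal LG=\sum_{a,b}D_{ab}\,e^{S}\partial_b\big(e^{-S}\partial_aG\big),\qquad S=\tfrac12\psi^{\rm T}D^{-1}A\psi-P.$$

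For $t\geqslant s$, the monomials in $\Psi_t-(B_t-B_s)$ solve a finite linear system of ODEs. Its coefficients are polynomials in $B_t-B_s$ and in the coefficients of $P$. Hence $\Psi_t$ is a polynomial in $\Psi_s$, with coefficients that are entire in $P$ and depend only on the noise after time $s$.

It follows that any polynomial $G$ in the solution and the noise after time $s$ has expectation

$$\nu_s(\tilde G), \tag{4}$$

where $\nu_s$ is the law of $\Psi_s$, and $\tilde G\in\Lambda$ is entire in $P$ and independent of $\nu_s$. For a polynomial in $\Psi_t$ alone, $\tilde G=e^{(t-s)\mathcal L}G$.

Let $X$ be Gaussian with covariance $A^{-1}D$ and put $Z=\omega(e^{P(X)})$. If $Z\neq0$, the Gibbs measure is $\rho(G)=Z^{-1}\omega(G(X)e^{P(X)})$. It is a multiple of the Berezin integral $\int Ge^{-S}\mathrm d\psi$.

**Lemma 3.** *Assume $Z\neq0$.*

*i. The solution with initial law $\rho$ is stationary, and its law is invariant under reversal of time.*

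*ii. Let $\theta>0$ and suppose that $\rho(He^{t\mathcal L}G)-\rho(H)\rho(G)=O(e^{-\theta t})$ for all $G,H$. Then $e^{t\mathcal L}G-\rho(G)=O(e^{-\theta t})$. In particular $0$ is a simple eigenvalue of $\mathcal L$, and the other eigenvalues have real part at most $-\theta$.*

**Proof.** Integration by parts gives

$$\rho(H\mathcal LG)=-(-1)^{|H|}\sum_{a,b}D_{ab}\,\rho(\partial_bH\,\partial_aG)=\rho((\mathcal LH)G).$$

Taking $H=1$ proves invariance. For $t_1\leqslant\dots\leqslant t_m$ the moments are $\rho\big(G_1e^{(t_2-t_1)\mathcal L}(G_2\cdots e^{(t_m-t_{m-1})\mathcal L}G_m)\big)$. Moving the semigroups to the left one at a time reverses the time.

For ii, the form $(H,G)\mapsto\rho(HG)$ is non-degenerate, because the Berezin pairing is non-degenerate and $e^{-S}$ is invertible. $\square$

## 4 Effective potentials

Fix $n\geqslant3$ and $\theta\in(0,1)$. Our fields $\psi$ and $\chi$ have components in $\mathbb R^2\otimes\mathbb R^n$. The following matrices act on the first factor:

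$$\gamma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\gamma_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$

They anticommute, and the matrices $J\gamma_j$ are symmetric. We put $\slashed\partial=\gamma_1\partial_1+\gamma_2\partial_2$ and $Q(\psi)=\frac12\psi^{\rm T}J\psi$.

### 4.1 Norms

A *leg* $\varphi_a$, $a\in\mathbb A$, is one of the following:

- a component of $\chi$;
- a component of $\partial_t^{\alpha_0}\partial_1^{\alpha_1}\partial_2^{\alpha_2}\psi$, with $\alpha_0\leqslant1$ and $\alpha_1+\alpha_2\leqslant2$.

In Section 5.6 there will be two copies of $(\psi,\chi)$. A *potential* is a formal series

$$U=\sum_{m=2,4,\dots}\ \sum_{a\in\mathbb A^m}\int\mathrm dz\int U_a(\mathrm dy_2\cdots\mathrm dy_m)\,\varphi_{a_1}(z)\varphi_{a_2}(z+y_2)\cdots\varphi_{a_m}(z+y_m),$$

where the kernels $U_a$ are finite complex measures. We identify two series if they define the same antisymmetric multilinear forms on Schwartz functions. Constant terms are always dropped.

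For a finite subset of $\mathbb R^3$, let $d$ be $\theta$ times its diameter in time, plus the square root of its diameter in space. Define

$$\|U\|_h=\inf\sum_mh^m\sum_{a\in\mathbb A^m}\int e^{d(0,y_2,\dots,y_m)}|U_a|(\mathrm dy),$$

with the infimum over all kernels representing $U$. This is a quotient norm of a Banach space. We will also use the *unweighted* norm, in which $d$ is replaced by $0$.

The form of degree $m$ is bounded by the $L^1$ norm of one argument and the $L^\infty$ norms of the others, taken for all the derivatives that occur as legs. Since $z$ is integrated against Lebesgue measure, these derivatives need only be defined almost everywhere. By mollification and dominated convergence, the value is still independent of the kernels when the $\psi$-components are only Lipschitz in time and the $\chi$-components are only bounded. This is why we never put derivatives on $\chi$.

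For $\ell<\infty$, we evaluate a potential on $\ell$-periodic fields by restricting $z$ to $\mathbb R\times[0,\ell)^2$.

### 4.2 Gaussian integration

A covariance $\Gamma$ of $(\psi,\chi)$ extends to all legs by differentiation. Put

$$\|\Gamma\|_1=\max_{a,b}\int e^{d(0,z)}|\Gamma_{ab}(z)|\mathrm dz,\qquad\Gamma^\ell(t,x)=\sum_{j\in\mathbb Z^2}\Gamma(t,x+\ell j),\qquad\Gamma^\infty=\Gamma.$$

Let $\Delta_\Gamma$ be the operator that contracts one pair of legs in all possible ways, so that $e^{\Delta_\Gamma}$ is Gaussian convolution. On a product of potentials, let $\Delta^{ij}_\Gamma$ contract a leg of the $i$-th factor with a leg of the $j$-th. Define $\mathcal T(V)=\sum_{q\geqslant1}\mathcal T_q(V,\dots,V)/q!$, where $\mathcal T_1=e^{\Delta_{\Gamma^\ell}}$ and

$$\mathcal T_q(V_1,\dots,V_q)=\sum_T\int\nu_T(\mathrm ds)\prod_{ij\in T}\Delta^{ij}_\Gamma\;\exp\Big(\sum_{i\leqslant j}s_{ij}\Delta^{ij}_{\Gamma^\ell}\Big)V_1\cdots V_q. \tag{5}$$

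The sum runs over the trees on $\{1,\dots,q\}$. Under $\nu_T$ the edges of $T$ carry independent uniform variables in $[0,1]$. The entry $s_{ij}$ is their minimum along the path from $i$ to $j$, and $s_{ii}=1$. The matrix $s$ is positive semidefinite.

For $\ell=\infty$, the tree formula of [4, 1] says that $\mathcal T(V)=\log e^{\Delta_\Gamma}e^V$, order by order in $V$. For $\ell<\infty$ the same identity holds on the torus, with covariance $\Gamma^\ell$. Indeed, in the tree formula on the torus, expand each tree line in its images and translate the subtree attached to that line. All other factors are periodic, and the result is (5). Thus (5) lets us compare different volumes in a single space of kernels.

For smooth covariances these operations do not depend on the kernels chosen. Non-smooth covariances will be applied to explicit local kernels, with one exception that is discussed in Section 5.6. Only the labels that occur in the potentials matter.

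**Lemma 4.** *Let $\kappa\geqslant4\|\Gamma^\ell\|_{\rm Pf}^{1/2}$ and $q\geqslant2$. In both the weighted and the unweighted norms,*

$$\|e^{\pm\Delta_{\Gamma^\ell}}V\|_h\leqslant\|V\|_{h+\kappa},\qquad\|\mathcal T_q(V_1,\dots,V_q)\|_h\leqslant(q-2)!\,\|\Gamma\|_1^{q-1}\prod_i\|V_i\|_{h+\kappa+2}.$$

*These expressions converge in norm if the potentials converge in norm, $\Gamma$ converges in $\|\cdot\|_1$, and $\Gamma^\ell$ converges pointwise with $\kappa$ fixed.*

**Proof.** The exponential leaves some legs external and replaces the others by a Pfaffian. By Lemma 2, each leg contributes at most $h+\kappa$. This proves the first bound.

For the second, let $V_i$ have degree $m_i$ and let $T$ have degrees $d_i$. There are $(q-2)!/\prod(d_i-1)!$ such trees, and $\prod m_i!/(m_i-d_i)!$ choices of the legs on the tree lines. The weight $d$ of the external legs is at most the sum of the weights of the vertices and of the tree lines. Integrating along the tree gives $\|\Gamma\|_1^{q-1}$. It remains to use

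$$\sum_{d_i}d_i\binom{m_i}{d_i}(h+\kappa)^{m_i-d_i}\leqslant(h+\kappa+2)^{m_i}.$$

The last statement follows by dominated convergence in the same sums and integrals. $\square$

**Definition 5.** *A potential is causal if its kernels, as distributions, are supported where the latest time among the legs of each copy that occurs is attained by a $\chi$-leg of that copy. A covariance is retarded if it pairs a $\chi$-leg only with $\psi$-legs of the same copy at strictly later times.*

In particular, every term of a causal potential contains a $\chi$.

**Lemma 6.** *Let $V$ be causal and let $\Gamma$ be retarded. For each copy assume one of the following: its $\psi\chi$ covariance is smooth and vanishes for small time differences, or its legs occur only in local terms without derivatives. Then $e^{\pm\Delta_{\Gamma^\ell}}V$ and $\mathcal T(V)$ are causal. A graph containing a leg of some copy contributes only to terms with a $\chi$-leg of that copy.*

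**Proof.** Before the contracted legs are integrated, a graph is supported where two conditions hold: each vertex satisfies Definition 5, and each contracted $\chi$ is strictly earlier than its partner. At such a point the latest time of a given copy is attained by a $\chi$-leg, and this leg cannot be contracted. The support condition passes to convergent sums of graphs. $\square$

### 4.3 Scaling and localization

For $L\geqslant4$, let $\mathsf S$ be the substitution

$$\psi\mapsto L^{-1/2}\psi(L^{-2}t,L^{-1}x),\qquad\chi\mapsto L^{-5/2}\chi(L^{-2}t,L^{-1}x).$$

Consider a term with $m_\chi$ legs $\chi$ and $m_\psi$ legs $\psi$. Let $|\alpha|$ be its total number of derivatives, with time derivatives counted twice. Then $\mathsf S$ replaces the weight $d$ by at most $d/2$, and multiplies the term by

$$L^{4-\frac52m_\chi-\frac12m_\psi-|\alpha|}. \tag{6}$$

If $m_\chi\geqslant1$, the exponent is at most $-1$ except when $(m_\chi,m_\psi,|\alpha|)$ is $(1,1,0)$, $(1,1,1)$ or $(1,3,0)$.

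Let $\pi U$ be the local potential made of terms of these three kinds that has the same Fourier data as $U$. The data are the value at zero momentum of the $\chi\psi^3$ kernel, and the value and spatial gradient at zero momentum of the $\chi\psi$ kernel. This defines a bounded projection that commutes with $\mathsf S$.

A potential is *symmetric* if it is invariant under the following transformations, which act in the same way on $\psi$ and $\chi$:

- the group $O(n)$;
- the matrix $e^{\pi J/4}$, combined with the quarter turn of the plane that preserves $\slashed\partial$;
- the reflection $\varphi(t,x)\mapsto i\gamma_1\varphi(t,x_1,-x_2)$.

**Lemma 7.** *If $U$ is symmetric, then $\pi U$ is a linear combination of*

$$\mathcal O_g=\int Q(\psi)\,\chi^{\rm T}J\psi,\qquad\mathcal O_\sigma=\int\chi^{\rm T}J\slashed\partial\psi,\qquad\mathcal O_r=\int\chi^{\rm T}J\psi.$$

**Proof.** Invariance under $O(n)$ forces the flavour indices to be contracted in pairs. The contraction of two $\psi$'s at the same point is antisymmetric in the spinor indices, so it is a multiple of $Q$. We are left with $\chi^{\rm T}M\psi$, $Q\chi^{\rm T}M\psi$ and $\sum_j\chi^{\rm T}M_j\partial_j\psi$, where $M,M_j$ are $2\times2$ matrices.

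The quarter turn restricts $M$ to the span of $1$ and $J$. It restricts $\sum M_j\partial_j$ to the span of $\slashed\partial$ and $J\slashed\partial$. The reflection changes the sign of $1$ and $\slashed\partial$, and it preserves $J$ and $J\slashed\partial$. $\square$

We denote the three coefficients by $\pi_gU$, $\pi_\sigma U$ and $\pi_rU$.

**Lemma 8.** *In both norms $\|\mathsf SU\|_h\leqslant L^4\|U\|_{h/2}$, and $\|\mathsf SU\|_h\leqslant L^{-1}\|U\|_h$ if every term of $U$ contains two $\chi$'s. If $U$ is a causal potential of one copy and $\pi U=0$, then $\|\mathsf SU\|_h\leqslant C_\theta L^{-1}\|U\|_h$ in the weighted norm, with $C_\theta$ independent of $L$ and $h$.*

**Proof.** The first two bounds follow from (6). For the third, take any kernels for $U$. In the terms of the three exceptional kinds, expand around the position $z=(t,x)$ of $\chi$. With $y=(y_0,\vec y)$ we have

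$$\psi(z+y)=\psi(z)+\vec y\cdot\nabla\psi(z)+y_0\int_0^1\partial_t\psi(t+sy_0,x+\vec y)\,\mathrm ds+\int_0^1(1-s)(\vec y\cdot\nabla)^2\psi(t,x+s\vec y)\,\mathrm ds.$$

For $\nabla\psi$ in a quadratic term, and successively for each $\psi$ in a quartic term, use the same expansion with the spatial part stopped one order earlier.

The local terms add up to $\pi U=0$. The remainders contain only admissible legs, and their exponent in (6) is at most $-1$. Their diameters have not increased, and their kernels have acquired factors bounded by $C(1+|y|)^2\leqslant C_\theta e^{d/2}$. The decrease of the weight under $\mathsf S$ absorbs these factors. $\square$

## 5 The Gross–Neveu model

### 5.1 Definition of the model

We set the mass equal to one and put

$$A=1-\Delta,\qquad D=-J(1+\slashed\partial).$$

Then $D^{\rm T}=-D$, $D^{\rm T}D=A$ and $DJ=1-\slashed\partial$. The free Majorana field has covariance $A^{-1}D=(J(1+\slashed\partial))^{-1}$. For even $n$ it is equivalent to $n/2$ Dirac fields.

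Space is the torus $\mathbb T_\ell$ of side $\ell\in[1,\infty)$, or the plane $\mathbb T_\infty=\mathbb R^2$. Spatial test functions are real Schwartz functions $f$, and space-time test functions are $\zeta\in C_c^\infty(\mathbb R)\otimes\mathcal S(\mathbb R^2)$. Both have $2n$ components and are periodized when $\ell<\infty$.

As in [2], we realize the noise on a Fock space with vacuum $\Omega$, here over $L^2(\mathbb R\times\mathbb T_\ell;\mathbb C^{2n})$:

$$\xi(\zeta)=\sqrt2\,\big[a^*(A^{1/4}\zeta)+a(A^{-1/4}D^{\rm T}\zeta)\big]. \tag{7}$$

These operators anticommute, and in the vacuum state

$$\omega(\xi(\zeta)\xi(\zeta'))=2\langle\zeta,D\zeta'\rangle,\qquad\omega(\xi(\zeta)^*\xi(\zeta'))=2\langle\zeta,A^{1/2}\zeta'\rangle .$$

Fix a real radial $\mathfrak a\in C_c^\infty(\mathbb R^2)$ with $\mathfrak a(0)=1$. We assume that its Fourier transform, with all derivatives, is $O(e^{-c|x|^{2/3}})$; Gevrey functions provide examples. Let $\mathfrak a_\varepsilon$ be the Fourier multiplier $\mathfrak a(\varepsilon p)$. For $\varepsilon>0$ the Ornstein–Uhlenbeck field

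$$X_t=\mathfrak a_\varepsilon\int_{-\infty}^te^{-(t-s)A}\xi(s)\,\mathrm ds$$

is a bounded continuous function of $(t,x)$ with values in $\mathcal A$.

For bare parameters $\beta=(g,\mu)$ put $P=\frac g2Q^2-\mu Q$, so that $\partial P=(gQ-\mu)J\psi$. For $\ell<\infty$ the regularized Gross–Neveu measure is

$$\rho_{\varepsilon,\ell}(G)=Z^{-1}\omega\Big(G(X_0)\exp\int_{\mathbb T_\ell}P(X_0)\Big).$$

On the torus we regard (1) as an equation for the finitely many Fourier modes with $\mathfrak a(\varepsilon p)\neq0$. It is then of the form (3), with $D$ replaced by $\mathfrak a_\varepsilon^2D$, and $\rho_{\varepsilon,\ell}$ is its Gibbs measure.

### 5.2 Stochastic quantization

Let $\mathcal W$ be the vector space spanned by the symbols $\psi_t(f)$, $t\in\mathbb R$, and $\xi(\zeta)$, which are linear in $f$ and $\zeta$. A joint law of a process and the noise is a functional on $\Lambda\mathcal W$. Let $\tau_t$ denote translation in time.

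**Theorem 9.** *Let $n\geqslant3$ and $\theta\in(0,1)$. There are $\lambda_0,\varepsilon_0>0$ such that, for each renormalized coupling $\lambda\in(0,\lambda_0]$, one can choose real parameters $g_{\varepsilon,\ell},\mu_{\varepsilon,\ell}$ for $0<\varepsilon\leqslant\varepsilon_0$ and $1\leqslant\ell\leqslant\infty$, with*

$$\lim_{\varepsilon\to0}g_{\varepsilon,\ell}\log\frac1\varepsilon=\frac{2\pi}{n-2}\qquad\text{uniformly in }\ell,$$

*for which the following statements hold.*

*i. Let $\ell<\infty$. Then $Z\neq0$. Zero is a simple eigenvalue of the generator of (1), and all other eigenvalues have real part at most $-\theta$. For any initial law at time $t_0$, the joint law of the solution and the noise converges as $t_0\to-\infty$. The limit $\omega_{\varepsilon,\ell}$ does not depend on the initial law, and its fixed time marginal is $\rho_{\varepsilon,\ell}$.*

*ii. For every $G\in\Lambda\mathcal W$ the following limits exist:*

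$$\omega_{\varepsilon,\infty}(G)=\lim_{\ell\to\infty}\omega_{\varepsilon,\ell}(G),\qquad\omega_{0,\ell}(G)=\lim_{\varepsilon\to0}\omega_{\varepsilon,\ell}(G),\qquad\omega_{0,\infty}(G)=\lim_{\varepsilon\to0,\ \ell\to\infty}\omega_{\varepsilon,\ell}(G).$$

*The last limit can be taken jointly or in either order. All these laws are stationary, have moments continuous in the times, and are reversible on polynomials in $\psi$. Uniformly in $\varepsilon$ and $\ell$,*

$$|\omega_{\varepsilon,\ell}(G\,\tau_tH)-\omega_{\varepsilon,\ell}(G)\omega_{\varepsilon,\ell}(H)|\leqslant C_{G,H}\,e^{-\theta|t|}. \tag{8}$$

*The fixed time marginal of $\omega_{0,\infty}$ is the continuum Gross–Neveu measure $\lim\rho_{\varepsilon,\ell}$. It is invariant under translations and rotations, and it is not Gaussian.*

*iii. For every $\ell\in[1,\infty]$ and $\varepsilon\in[0,\varepsilon_0]$ there is an unbounded Grassmann random variable $(\Psi^\varepsilon,\xi)$ on the Fock space of the noise, with $\xi$ given by (7) and with law $\omega_{\varepsilon,\ell}$. The vectors $G(\Psi^\varepsilon,\xi)\Omega$ are determined by this law. They depend only on the noise up to the latest time occurring in $G$. For $\varepsilon>0$ the field $\Psi^\varepsilon$ solves (1), and*

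$$(\Psi^\varepsilon,\xi)\longrightarrow(\Psi^0,\xi)\quad\text{in }L^2\text{ as }\varepsilon\to0.$$

The proof takes the rest of the paper. Section 5.3 expresses the moments through an effective potential when $\beta$ is very small. Section 5.4 chooses the bare parameters and controls this potential uniformly in the cut-offs. Parts i and ii are proved in Section 5.5, and part iii in Section 5.6.

**Remark 10.** The generator is not self-adjoint for any evident positive scalar product, so the gap in i does not come from a Poincaré inequality. The free gap is $1$, and $\theta$ can be taken arbitrarily close to it. The limit does not depend on $\mathfrak a$, because $\mathfrak a$ does not enter the construction of Proposition 14 at $\varepsilon=0$. We do not discuss reflection positivity, nor the matching of $\lambda$ with the parameters of [15, 14, 12].

### 5.3 The response field

Fix $\varepsilon>0$ and let $R(t)=\mathbb 1_{t>0}\,\mathfrak a_\varepsilon^2De^{-tA}$. This is an integrable kernel on $\mathbb R^3$. For $|\beta|$ small, depending on $\varepsilon$, the equation

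$$\Psi=X+R*\partial P(\Psi) \tag{9}$$

has a unique solution near $X$ in $C_b(\mathbb R\times\mathbb T_\ell;\mathcal A)$, by the contraction principle. This is the stationary solution of [2, Theorem 56]. It is adapted and holomorphic in $\beta$. We call it the *perturbative solution*.

Introduce a Grassmann Gaussian $(\psi,\chi,\xi)$ with expectation $\langle\cdot\rangle$, as follows. The pair $(\psi,\xi)$ has the covariance of $(X,\xi)$. The covariance $\langle\psi(z)\chi(z')^{\rm T}\rangle$ is $R(z-z')$, periodized if $\ell<\infty$. All other covariances involving $\chi$ vanish. Put

$$\mathcal V=\int\chi^{\rm T}\partial P(\psi)=g\,\mathcal O_g-\mu\,\mathcal O_r,\qquad V_{-1}=\log e^{\Delta}e^{\mathcal V},$$

where $\Delta$ is the contraction operator for the covariance of $(\psi,\chi)$. For $v_1,\dots,v_m\in\mathcal W$, let $V_{-1}[v_1,\dots,v_m]$ be the result of contracting the legs of the degree $m$ part of $V_{-1}$ with the $v_i$ in all possible ways.

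**Lemma 11.** *As power series in $\beta$, the cumulants of the perturbative solution and the noise are*

$$\omega^{\rm c}(v_1,\dots,v_m)=\delta_{m,2}\langle v_1v_2\rangle+V_{-1}[v_1,\dots,v_m]. \tag{10}$$

**Proof.** Let $\mathcal E(G)$ be the power series in $(\psi,\xi)$ obtained by contracting all the $\chi$'s in $Ge^{\mathcal V}$. Each vertex has exactly one $\chi$, and it must be joined to a $\psi$ at a strictly later time. These lines cannot close a cycle, so they form a forest rooted at the legs of $G$. Consequently

$$\mathcal E(1)=1,\qquad\mathcal E(GH)=\mathcal E(G)\mathcal E(H),\qquad\mathcal E(\psi)=\psi+R*\mathcal E(\partial P(\psi)).$$

Hence $\mathcal E(\psi)$ is the power series solution of (9) with $\psi$ in place of $X$, and $\omega(G(\Psi,\xi))=\langle Ge^{\mathcal V}\rangle$. The cumulants are the sums of connected graphs, which is (10). $\square$

### 5.4 The flow of effective potentials

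Fix $L\geqslant4$ with $C_\theta/L\leqslant1/2$, and put $\varepsilon_0=1/L$. Let $K\geqslant1$ be the largest integer with $\varepsilon L^K\leqslant1$, and let $K=\infty$ if $\varepsilon=0$. Implicit constants may depend on $n,\theta,\mathfrak a,L$, but not on $\varepsilon,\ell,\lambda$ or the scale $k$.

For a function $w$ on $(0,\infty)$, let $\Gamma[w]$ be the retarded covariance on the plane with $\psi\psi$ and $\psi\chi$ entries

$$C[w](t)=\mathfrak a_\varepsilon^2D\int_{|t|}^\infty w(s)e^{-sA}\mathrm ds,\qquad R[w](t)=\mathbb 1_{t>0}\,w(t)\,\mathfrak a_\varepsilon^2De^{-tA}.$$

It is invariant under the symmetries of Section 4.3. For $t>0$ it satisfies

$$R[w]=-\partial_tC[w]. \tag{11}$$

The covariance of Section 5.3 is $\Gamma[1]^\ell$.

Choose a smooth $\Phi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Define

$$\Gamma_{\leqslant k}=\Gamma[\Phi(L^{2k}\,\cdot)]\quad(0\leqslant k<K),\qquad\Gamma_{\leqslant K}=\Gamma[1],\qquad\Gamma_{\leqslant-1}=0.$$

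Put $\Gamma_{<k}=\Gamma_{\leqslant k-1}$ and $\Gamma_k=\Gamma_{\leqslant k}-\Gamma_{<k}$.

Objects with index $k$ are written in the *units of scale $k$*, in which $\mathsf S$ leads from scale $k$ to scale $k-1$ and scale $0$ has the original units. This replaces $D$, $A$, $\varepsilon$, $\ell$ and $w(s)$ by

$$-J(L^{-k}+\slashed\partial),\qquad L^{-2k}-\Delta,\qquad\varepsilon L^k,\qquad\ell L^k,\qquad w(L^{-2k}s).$$

We keep the superscript $\ell$ for periodization.

**Lemma 12.** *For $0\leqslant k\leqslant K$, the norms $\|\Gamma_k\|_1$, $\|\Gamma_k^\ell\|_{\rm Pf}$, $\|\Gamma^\ell_{\leqslant k}\|_{\rm Pf}$ and $\|\Gamma^\ell_{<k}\|_{\rm Pf}$ are uniformly bounded. For $k=K$ only legs without derivatives are included. For $k<K$ these covariances are smooth and their $\psi\chi$ entries vanish for $t<1$. At fixed $k$, as $\varepsilon\to0$ or $\ell\to\infty$ or both, $\Gamma_k$ converges in $\|\cdot\|_1$ and the periodized covariances converge pointwise.*

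The proof is in Section 5.7.

Let $\kappa$ bound all the resulting constants in Lemma 4, and also those for the two copies in Section 5.6. Put $h=2(3\kappa+2)$ and $\|\cdot\|=\|\cdot\|_h$. Write $\mathcal T_k$ for the map $\mathcal T$ of the covariance $\Gamma_k$, and $\Delta_{\leqslant k},\Delta_{<k}$ for the contraction operators of $\Gamma^\ell_{\leqslant k},\Gamma^\ell_{<k}$.

The effective potentials are $V_K=\mathcal V$ and $V_{k-1}=\mathsf S\mathcal T_k(V_k)$ for $k\geqslant1$. We use their Wick coefficients $U_k=e^{\Delta_{\leqslant k}}V_k$, which satisfy

$$U_{k-1}=\mathsf SU_k+N_k(U_k),\qquad N_k(U)=\mathsf S\big[e^{\Delta_{<k}}\mathcal T_k(e^{-\Delta_{\leqslant k}}U)-U\big]. \tag{12}$$

Gaussian convolutions compose, so $V_{-1}=\mathcal T_0(e^{-\Delta_{\leqslant0}}U_0)$ as a power series in $\beta$, on periodic fields if $\ell<\infty$.

The linear term in $N_k$ cancels. Lemmas 4, 8 and 12 show that $N_k$ is holomorphic on a fixed ball and that

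$$\|N_k(U)\|\lesssim\|U\|^2,\qquad\|N_k(U)-N_k^{(2)}(U)\|\lesssim\|U\|^3,\qquad\|V_{-1}-U_0\|_{h/2}\lesssim\|U_0\|^2, \tag{13}$$

where $N_k^{(2)}$ is the quadratic part. By Lemma 6, $N_k$ preserves the closed subspace of symmetric causal potentials, in which we work from now on.

At $k=K$ we only allow $U$ in the span of $\mathcal O_g$ and $\mathcal O_r$. Since $R$ vanishes at equal times, Lemma 7 gives $e^{\Delta_{\leqslant K}}\mathcal O_g=\mathcal O_g+c\,\mathcal O_r$ for a real constant $c$. Therefore $\beta\mapsto U_K=g\,\mathcal O_g+r_K\mathcal O_r$ is a linear isomorphism onto this span.

**Lemma 13.** *Let $U=g\,\mathcal O_g+\sigma\mathcal O_\sigma$, with $\sigma=0$ if $k=K$. Then $\pi_gN_k^{(2)}(U)=b_kg^2$ and $\pi_\sigma N_k^{(2)}(U)=O(g^2)$. There is a bounded function $\eta$, decreasing to zero, such that*

$$|b_k-b|\leqslant\eta(\min(k,K-k)),\qquad b:=\frac{n-2}{2\pi}\log L.$$

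This is also proved in Section 5.7. Put $\lambda_k=(\lambda^{-1}+bk)^{-1}$.

**Proposition 14.** *For $\lambda$ small, $\varepsilon\in[0,\varepsilon_0]$ and $\ell\in[1,\infty]$, equation (12) has a real solution*

$$U_k=g_k\mathcal O_g+\sigma_k\mathcal O_\sigma+r_k\mathcal O_r+W_k,\qquad\pi W_k=0,\qquad0\leqslant k\leqslant K.$$

*It satisfies $g_0=\lambda$ and $r_0=0$, and also $\sigma_K=0$ and $W_K=0$ if $K<\infty$. Moreover*

$$|g_k|\leqslant2\lambda_k,\qquad|\sigma_k|\leqslant\lambda_k^{0.9},\qquad|r_k|,\ \|W_k\|\leqslant\lambda_k^{1.7}.$$

*As $K\to\infty$, $g_K/\lambda_K\to1$ uniformly in $\ell$. Each $U_k$ is continuous in $\lambda$. As $\varepsilon\to0$ or $\ell\to\infty$ or both, it converges to the $U_k$ of the limiting parameters.*

**Proof.** Write $g_k=\lambda_k/(1+e_k)$. Consider complex sequences $u=(e_k,\sigma_k,r_k,W_k)_k$ with $\sigma_K=0$ and $W_K=0$, normed by

$$\sup_k\max\big(2|e_k|,\ \lambda_k^{-0.9}|\sigma_k|,\ \lambda_k^{-1.7}|r_k|,\ \lambda_k^{-1.7}\|W_k\|\big).$$

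Abbreviate $N_j=N_j(U_j)$. On the unit ball $\|U_j\|\lesssim\lambda_j^{0.9}$, so (13) and Lemma 13 give

$$\|N_j\|\lesssim\lambda_j^{1.8},\qquad\pi_gN_j=b_jg_j^2+O(\lambda_j^{2.6}),\qquad|\pi_\sigma N_j|\lesssim\lambda_j^2. \tag{14}$$

We have $\mathsf S\mathcal O_g=\mathcal O_g$, $\mathsf S\mathcal O_\sigma=\mathcal O_\sigma$ and $\mathsf S\mathcal O_r=L\mathcal O_r$. Hence (12), with the stated boundary conditions, holds at any fixed point of the map $\mathcal F\colon u\mapsto u'$ defined by

$$e_k'=\lambda_k\sum_{j=1}^k\Big[\frac{\pi_gN_j}{g_j(g_j+\pi_gN_j)}-b\Big],\qquad\sigma_k'=\sum_{k<j\leqslant K}\pi_\sigma N_j,$$

$$r_k'=-\sum_{j=1}^kL^{-(k-j+1)}\pi_rN_j,\qquad W_k'=\sum_{k<j\leqslant K}\mathsf S^{j-k-1}(1-\pi)N_j.$$

The first formula is $g_{j-1}=g_j+\pi_gN_j$, summed in the variable $1/g_j$.

We estimate the four components. By (14) the bracket equals $b_j-b+O(\lambda_j^{0.6})$. Since $\eta$ is decreasing,

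$$|e_k'|\leqslant2\lambda_k\sum_{i=0}^k\eta(i)+C\lambda_k^{0.6}. \tag{15}$$

The sum is $o(k)$, and $\lambda_k\leqslant\min(\lambda,1/(bk))$. So the right side tends to zero as $\lambda\to0$, uniformly in $k$. It also tends to zero as $k\to\infty$.

Next, $|\sigma_k'|\lesssim\sum_{j>k}\lambda_j^2\lesssim\lambda_k$. Finally $|r_k'|+\|W_k'\|\lesssim\lambda_k^{1.8}$. For $r'_k$ we use $\lambda_{j-1}/\lambda_j\leqslant1+b\lambda$, and for $W'_k$ we use Lemma 8.

Thus $\mathcal F$ is holomorphic on the unit ball and maps it into a ball whose radius tends to zero with $\lambda$. By the Cauchy estimates, for small $\lambda$ it is a contraction of the ball of radius $1/2$, with Lipschitz constant at most $1/2$. Its fixed point is real, because it is the limit of the iterates of $0$. Estimate (15) gives $g_K/\lambda_K\to1$.

It remains to prove convergence. Extend all sequences by zero beyond $K$. Suppose that the parameters converge, and that sequences in the ball converge at each fixed $k$. By Lemmas 4 and 12 each $N_j$ converges. The sums defining $\mathcal F$ have summable majorants, so the images also converge at each fixed $k$. By induction this holds for every iterate of $0$. The iterates approach the fixed point uniformly in the parameters, and the claim follows. $\square$

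For $\varepsilon>0$ we define $\beta_{\varepsilon,\ell}=(g_{\varepsilon,\ell},\mu_{\varepsilon,\ell})$ as the bare parameters corresponding to this $U_K$. Then $g_{\varepsilon,\ell}=g_K\sim1/(bK)$, which is the asymptotics stated in Theorem 9.

### 5.5 Removal of the cut-offs

Fix a constant $\delta>0$, small compared with the radius of the ball in (13). For $\varepsilon>0$, start the recursion (12) from an arbitrary $\beta\in\mathbb C^2$. The set of $\beta$ for which $\|U_k\|<\delta$ for all $0\leqslant k\leqslant K$ is open and invariant under conjugation. Let $\mathcal B=\mathcal B_{\varepsilon,\ell}$ be its connected component containing $0$.

For small $\lambda_0$, the path $\lambda\mapsto\beta_{\varepsilon,\ell}$ stays in this open set. It is continuous and tends to $0$ with $\lambda$. Hence

$$\beta_{\varepsilon,\ell}\in\mathcal B .$$

On $\mathcal B$ the potential $V_{-1}$ is holomorphic and bounded. We define a functional $\omega^\beta$ on $\Lambda\mathcal W$ by taking (10) as its cumulants, and we put $\omega_{\varepsilon,\ell}=\omega^{\beta_{\varepsilon,\ell}}$. For $\varepsilon=0$ we use the same formula, with $U_0$ from Proposition 14.

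**Lemma 15.** *Formula (10) is well defined. The moments of $\omega^\beta$ are holomorphic on $\mathcal B$ and continuous in the times. For small $\beta$ they are those of the perturbative solution. Uniformly in $\varepsilon$, $\ell$ and $\beta\in\mathcal B$,*

$$|\omega^{\rm c}(\tau_{t_1}v_1,\dots,\tau_{t_m}v_m)|\leqslant C_{v_1,\dots,v_m}\,e^{-\theta\max_{i,j}|t_i-t_j|}.$$

*The same bound holds for $\varepsilon=0$, and the laws $\omega_{\varepsilon,\ell}$ converge as stated in Theorem 9.ii.*

**Proof.** We evaluate $V_{-1}$ on the functions $F_v(z)=\langle v\,\varphi(z)\rangle$. For $v=\psi_0(f)$ the two components are, up to signs,

$$\mathfrak a_\varepsilon^2DA^{-1}e^{-|t|A}f\qquad\text{and}\qquad\mathbb 1_{t<0}\,\mathfrak a_\varepsilon^2De^{-|t|A}f.$$

For $v=\xi(\zeta)$ they are $2\mathfrak a_\varepsilon D\int_{-\infty}^te^{-(t-s)A}\zeta(s)\,\mathrm ds$ and $0$.

In both cases the $\psi$-component is Lipschitz in time and smooth in space, and the $\chi$-component is bounded. So Section 4.1 applies. Since $\theta<1$, the function $e^{\theta|t|}F_v$ is bounded and integrable, and so are the derivatives that occur as legs. On the torus one argument stays as it is and the others are periodized, which preserves the $L^\infty$ bounds for $\ell\geqslant1$.

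The weight in the norm of $V_{-1}$ now gives the exponential decay. Continuity in the times follows by dominated convergence, and holomorphy follows from that of $V_{-1}$. Lemma 11 identifies the Taylor series at $\beta=0$.

Finally, when cut-offs are removed, $V_{-1}$ converges in norm by Proposition 14 and Lemma 4. The functions $F_v$ converge in $L^1$, and their periodizations converge boundedly almost everywhere. Hence the cumulants converge. $\square$

**Proof of Theorem 9.i.** Let $\ell<\infty$, and let $G$ be a polynomial in the solution and the noise after time $s$. For $\beta=0$ the generator is triangular with respect to the degree, and $0$ is a simple eigenvalue. It remains simple for small $\beta$, so the Gibbs measure is then the only invariant law. It is therefore the fixed time law of the perturbative solution. By (4), for small $\beta$,

$$Z(\beta)\,\omega^\beta(G)=\omega\Big(\tilde G(X_0)\exp\int_{\mathbb T_\ell}P(X_0)\Big). \tag{16}$$

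Both sides are holomorphic on $\mathcal B$, so (16) holds on all of $\mathcal B$.

As in [2, Remark 41], take $G=\exp(-\int P(\psi_s))$. The right side equals $1$, so $Z\neq0$. Then (16) says that after time $s$ the functional $\omega^\beta$ is the law of the solution started from the Gibbs measure.

Expanding moments in cumulants, Lemma 15 gives (8). Lemma 3.ii now gives the statement about the spectrum. For an initial law $\nu$ at time $t_0<s$, the expectation of $G$ is $\nu(e^{(s-t_0)\mathcal L}\tilde G)$. As $t_0\to-\infty$ it tends to $\rho_{\varepsilon,\ell}(\tilde G)=\omega_{\varepsilon,\ell}(G)$. $\square$

**Proof of Theorem 9.ii.** Convergence, continuity and (8) follow from Lemma 15. Stationarity, reversibility and the identification of the marginal pass to the limit from Lemma 3.i and part i. For $\ell=\infty$ the perturbative solution is covariant under translations and rotations. The invariance of its law persists under analytic continuation and in the limit $\varepsilon\to0$.

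Now let $\varepsilon=0$ and $\ell=\infty$. By (13) and Proposition 14, the quartic part of $V_{-1}$ is $\lambda\mathcal O_g+O(\lambda^{1.7})$. Contract $\mathcal O_g$ with $\psi_0(f_1),\dots,\psi_0(f_4)$. One of the four lines is $R$ and the other three are $C$. By (11), the sum over the four choices is a total derivative in time. Its integral is the contraction of $\int\frac12Q^2\,\mathrm dx$ with the static covariance $A^{-1}D$.

Choose the $f_i$ so that the functions $A^{-1}Df_i$ are the four basis vectors of two flavours, multiplied by one positive Schwartz function. This contraction is then a constant $c\neq0$. The fixed time cumulant equals $c\lambda+O(\lambda^{1.7})$, which is non-zero for small $\lambda_0$. $\square$

### 5.6 The strong solution

Fix $\ell\in[1,\infty]$. For $G\in\Lambda\mathcal W$ and small $\beta$, let $\Upsilon^\varepsilon_G(\beta)=G(\Psi,\xi)\Omega$, where $\Psi$ is the perturbative solution.

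**Lemma 16.** *The function $\langle\Upsilon_G^{\varepsilon_1}(\bar\beta_1),\Upsilon_H^{\varepsilon_2}(\beta_2)\rangle$ extends holomorphically to $\mathcal B_{\varepsilon_1,\ell}\times\mathcal B_{\varepsilon_2,\ell}$. The extension is continuous in the times and the test functions. It is bounded uniformly in the parameters and under translations of the test functions. Its value at $(\beta_{\varepsilon_1,\ell},\beta_{\varepsilon_2,\ell})$ has a limit as $\varepsilon_1,\varepsilon_2\to0$ independently.*

**Proof.** We may assume that $G$ is a real monomial and that $\varepsilon_1\geqslant\varepsilon_2$, so that $K_1\leqslant K_2$.

*Step 1: two copies.* The field $i\xi^*$ is a Grassmann noise with the same covariance as $\xi$. Reversing $j$ anticommuting factors gives the sign $(-1)^{j(j-1)/2}$. Hence the adjoint of $\xi(\zeta_1)\cdots\xi(\zeta_j)$ is the same monomial in $i\xi^*$, multiplied by $1$ for even $j$ and by $-i$ for odd $j$.

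Equation (9) has real coefficients apart from $\beta$. So, up to this factor, the adjoint of $G(\Psi,\xi)$ at $\bar\beta_1$ is $G$ evaluated on the solution with parameters $\beta_1$ driven by $i\xi^*$.

By Wick's rule, our scalar product is therefore, up to the same factor, a moment of two solutions driven by a joint Grassmann Gaussian $(\xi^1,\xi^2)$ with

$$\langle\xi^1(\zeta)\xi^2(\zeta')\rangle=2i\langle\zeta,A^{1/2}\zeta'\rangle .$$

Lemma 11 applies to this pair, with the vertex $\mathcal V^1+\mathcal V^2$. The only new covariance between legs is $\langle\psi^1(\psi^2)^{\rm T}\rangle=C^\times[1]$, where

$$C^\times[w](t)=i\,\mathfrak a_{\varepsilon_1}\mathfrak a_{\varepsilon_2}A^{1/2}\int_{|t|}^\infty w(s)e^{-sA}\mathrm ds.$$

We decompose $C^\times$ with the weights $w$ of the first copy, and we use unweighted norms from now on.

At the scales $k>K_1$ only the second copy is integrated. At scale $K_1$ the legs of the first copy carry no derivatives. With this restriction, Lemma 12 also holds for the covariance of the pair, as we check in Section 5.7.

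At scale $K_1$ the covariance $C^\times$ is only Lipschitz in time, and a leg $\partial_t\psi^2$ may act on it. It then joins two different vertices, whose time difference is integrated against Lebesgue measure. As in Section 4.1, mollification shows that the result does not depend on the kernels chosen.

*Step 2: the mixed terms.* By Lemma 6, the potential of the pair has the form

$$U_k=U_k^1+U_k^2+Y_k,\qquad k\leqslant K_1.$$

Here $U^1_k$ and $U^2_k$ are the one-copy potentials of Section 5.5, and every term of $Y_k$ contains both $\chi^1$ and $\chi^2$. Moreover $Y_{K_1}=0$ and

$$Y_{k-1}=\mathsf SY_k+\text{mixed part of }N_k(U_k^1+U_k^2+Y_k). \tag{17}$$

By Lemma 8 and (13),

$$\|Y_{k-1}\|\leqslant\tfrac14\|Y_k\|+C(2\delta+\|Y_k\|)^2.$$

If $\delta$ was chosen small enough, (17) preserves the ball $\|Y\|\leqslant\delta$. By the Cauchy estimates, its Lipschitz constant on this ball is at most $1/2$. Thus the flow of the pair is bounded and holomorphic on $\mathcal B_{\varepsilon_1,\ell}\times\mathcal B_{\varepsilon_2,\ell}$.

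The functions $F_v$ acquire new components, in which $D$ is replaced by $iA^{1/2}$. They satisfy the same bounds as before. The proof of Lemma 15 gives the extension, its boundedness and its continuity.

*Step 3: the limit.* At $\varepsilon_1=\varepsilon_2=0$, recursion (17) has a solution $(Y_k^0)_{k\geqslant0}$ in the ball. To obtain it, start from zero at a scale that tends to infinity, and use the Lipschitz bound. For fixed $k$, Proposition 14 and Lemma 4 give

$$\|Y_{k-1}-Y_{k-1}^0\|\leqslant\tfrac12\|Y_k-Y_k^0\|+o(1)\qquad\text{as }\varepsilon_1,\varepsilon_2\to0.$$

Iterating shows that $\limsup\|Y_0-Y_0^0\|\leqslant2^{1-k}\delta$ for every $k$. So $Y_0$ converges, and the moments converge as in Lemma 15. $\square$

**Proof of Theorem 9.iii.** *Continuation of the vectors.* Fix $\varepsilon>0$ and $G$. Let $\mathcal K(\beta',\beta)$ be the extension of $\langle\Upsilon_G(\beta'),\Upsilon_G(\beta)\rangle$ given by Lemma 16. We use a classical argument for positive definite kernels.

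Suppose that $\Upsilon_G$ has been continued along a path in $\mathcal B$ to a neighbourhood of $\beta_0$. By the identity theorem, its scalar products there are still given by $\mathcal K$. So the squared norm of its Taylor coefficient of order $\alpha$ at $\beta_0$ is the Taylor coefficient of $\mathcal K$ of order $(\alpha,\alpha)$. By the Cauchy estimates, the Taylor series of $\Upsilon_G$ converges on every polydisc centred at $\beta_0$ and contained in $\mathcal B$.

Hence $\Upsilon_G$ continues along every path in $\mathcal B$. Its values stay in the closed span of the vectors $\Upsilon_G(\beta')$ with $\beta'$ small, and their scalar products with these vectors are given by $\mathcal K$. The continuation is therefore single valued.

Put $\Upsilon^\varepsilon_G=\Upsilon_G^\varepsilon(\beta_{\varepsilon,\ell})$. All scalar products of these vectors are given by Lemma 16. The four terms in $\|\Upsilon_G^{\varepsilon_1}-\Upsilon_G^{\varepsilon_2}\|^2$ thus have the same limit, and they cancel. Hence $\Upsilon_G^\varepsilon$ converges in norm to a vector $\Upsilon_G^0$.

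For small $\beta$, the vector $\Upsilon_G$ lies in the Fock space of the noise up to the latest time in $G$. This closed subspace is preserved by continuation and by limits.

*The operators.* The operator $O=A^{-1/2}D^{\rm T}$ is real and orthogonal. Define an antiunitary operator $\Theta$ by

$$\Theta\,a^*(u_1)\cdots a^*(u_j)\Omega=a^*(O\bar u_j)\cdots a^*(O\bar u_1)\Omega.$$

By (7), $\Theta Y\Omega=Y^*\Omega$ for every normal ordered monomial $Y$ in $\xi$. The same then holds on the closed algebra generated by $\xi$. Therefore

$$\langle\Theta\Upsilon_G,\Upsilon_H\rangle=\omega^\beta(GH) \tag{18}$$

for small $\beta$. Both sides are holomorphic in $\beta$, so (18) holds for $\Upsilon^\varepsilon$ and $\omega_{\varepsilon,\ell}$. It also holds in the limit $\varepsilon=0$. In the same way $\Upsilon^\varepsilon_{\xi(\zeta)H}=\xi(\zeta)\Upsilon_H^\varepsilon$.

The space $\mathcal D^\varepsilon=\{\Upsilon^\varepsilon_H:H\in\Lambda\mathcal W\}$ is dense, because it contains all polynomials in $\xi$ applied to $\Omega$. On this space we define

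$$G(\Psi^\varepsilon,\xi)\,\Upsilon_H^\varepsilon:=\Upsilon_{GH}^\varepsilon.$$

By (18), $\langle\Theta\Upsilon^\varepsilon_{G'},\Upsilon^\varepsilon_{GH}\rangle=\langle\Theta\Upsilon^\varepsilon_{G'G},\Upsilon^\varepsilon_H\rangle$ for all $G'$. The vectors $\Theta\Upsilon^\varepsilon_{G'}$ are dense, so the operator is well defined and closable.

We obtain an unbounded Grassmann random variable with law $\omega_{\varepsilon,\ell}$, and it converges in $L^2$. Taking $G$ in (18) to be a polynomial in $\xi$ shows that the law determines $\Upsilon^\varepsilon_H$.

*The equation.* For $\varepsilon>0$ the fields have compact Fourier support. Their values at points are therefore values on Schwartz test functions. Test (1) with a function $\zeta$ and apply it to $\Upsilon_H$. This gives an identity between integrals of vectors of the form $\Upsilon_{GH}(\beta)$.

By Lemma 16 the integrands are continuous and have integrable bounds, uniformly in $\beta\in\mathcal B$. So both sides are holomorphic. The identity holds for small $\beta$, and hence at $\beta_{\varepsilon,\ell}$. Thus $\Psi^\varepsilon$ solves (1) on $\mathcal D^\varepsilon$. $\square$

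### 5.7 Some auxiliary results

**Proof of Lemma 12.** In the units of scale $k$, the weight of $\Gamma_k$ is

$$w(s)=\begin{cases}\Phi(s),&k=0,\\ \Phi(s)-\Phi(s/L^2),&0<k<K,\\ 1-\Phi(s/L^2),&k=K.\end{cases}$$

Since $\varepsilon L^k\leqslant1$, the kernel of the mollifier has bounded $L^1$ norm with weight $e^{|x|^{1/2}}$. It is an approximate identity in this space as $\varepsilon L^k\to0$.

Let $k<K$. Then $w$ vanishes for $s\leqslant1$, so $C[w]$ is constant in $t$ near $0$ and both kernels are smooth. For $k>0$ the weight has bounded support. For $k=0$ the mass supplies a factor $e^{-s}$, and $\theta<1$. The Gaussian bounds on the heat kernel therefore give $\|\Gamma_k\|_1\lesssim1$, together with the asserted convergence in $\|\cdot\|_1$.

The space-time Fourier transforms decay faster than any power, uniformly in the parameters. So (2) holds with $\Gamma^+=0$. Periodization replaces the integral over spatial momenta by a Riemann sum of mesh at most $2\pi$, which is also bounded. These sums converge to the integral as the period tends to infinity.

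Let $k=K$. Now $\varepsilon L^K>1/L$, so the spatial momenta lie in a fixed compact set. We let the derivative in $D$ act on the mollifier, and obtain $\|\Gamma_K\|_1\lesssim1$. The Fourier transform of $C[w]$ in time is $O((1+p_0^2)^{-1})$, so $C[w]$ can be put in $\Gamma^0$. Extend $w$ smoothly, with compact support, to negative times. Then $R[w]=\mathbb 1_{t>0}\Gamma^+$, where $\Gamma^+=w(t)\mathfrak a_\varepsilon^2De^{-tA}$ has rapidly decaying Fourier transform. This bounds $\|\Gamma_K^\ell\|_{\rm Pf}$.

In the units of scale $k$, the slice of scale $j\leqslant k$ is dilated and multiplied by at most $L^{-(k-j)}$. Dilations preserve $\|\cdot\|_{\rm Pf}$. Summing over $j$ gives the bounds for $\Gamma^\ell_{\leqslant k}$ and $\Gamma^\ell_{<k}$.

It remains to treat $C^\times$. The Fourier estimates are unchanged, because the symbol of $A^{1/2}$ has the same size as that of $D$. For the unweighted $L^1$ bound we use

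$$A^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-sA})s^{-3/2}\,\mathrm ds,$$

which gives $\|A^{1/2}f\|_{L^1}\lesssim\|f\|_{L^1}+\|Af\|_{L^1}$, uniformly in the mass.

At scale $K_1$ at most one time derivative acts on $C^\times$, and

$$\partial_tC^\times[w]=-i\operatorname{sign}(t)\,w(|t|)\,\mathfrak a_{\varepsilon_1}\mathfrak a_{\varepsilon_2}A^{1/2}e^{-|t|A}.$$

This is of the time ordered form in (2), with the same estimates as for $R[w]$. Spatial derivatives are harmless, because the momenta lie in a compact set. $\square$

**Proof of Lemma 13.** The self-contractions in (12) cancel, and (5) gives

$$N_k^{(2)}(U)=\frac12\,\mathsf S\int_0^1\mathrm ds\;\Delta^{12}_{\Gamma_k}\exp\big(\Delta^{12}_{s\Gamma_k^\ell+\Gamma^\ell_{<k}}\big)\,U\,U. \tag{19}$$

*Terms containing $\sigma$.* If $\mathcal O_\sigma$ and $\mathcal O_g$ are joined by one line, the result is quartic. It vanishes at zero momentum, because of the derivative in $\mathcal O_\sigma$. If they are joined by two lines, both external legs sit at $\mathcal O_g$, and the result is a multiple of $\mathcal O_r$. Two vertices $\mathcal O_\sigma$ joined by one line give a quadratic kernel that vanishes to second order at zero momentum.

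So $\pi_g$ and $\pi_\sigma$ see only the term in $g^2$, and its coefficients are bounded by (13). The coefficient $b_k$ comes from the graphs with two lines.

*The limit of $b_k$.* Let $k\to\infty$ and $K-k\to\infty$, with arbitrary $\ell\geqslant1$. By the previous proof, $\Gamma_k$ converges in $L^1$ to the slice with no mass and no mollifier. The covariances $\Gamma^\ell_{\leqslant k}$ and $\Gamma^\ell_{<k}$ converge boundedly and pointwise to the corresponding $\Gamma_\leqslant=\Gamma[\Phi]$ and $\Gamma_<=\Gamma[\Phi(\cdot/L^2)]$. Indeed, each rescaled slice converges and the tails are geometric.

Hence $b_k$ has a limit along every such sequence. This gives the function $\eta$, once we show that the limit is $b$. By (19), the limit is the coefficient $\pi_g$ of

$$\tfrac14\big[(\Delta^{12}_{\Gamma_\leqslant})^2-(\Delta^{12}_{\Gamma_<})^2\big]\mathcal O_g\mathcal O_g.$$

*Reduction to a static graph.* Note that $\mathcal O_g=\int\partial_\tau\frac12Q(\psi+\tau\chi)^2|_{\tau=0}$. Let $\mathsf B(c,c')(\psi,\psi')$ be the result of joining $\frac12Q(\psi)^2$ and $\frac12Q(\psi')^2$ by two lines with covariance matrices $c$ and $c'$. It is symmetric in $c,c'$.

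A term with exactly one external $\chi$ has one line $R$ and one line $C$. There are four ways to choose the line $R$ and the earlier vertex. On constant external fields we therefore obtain

$$\partial_\tau\big|_{\tau=0}\int_0^\infty\mathrm dt\int\mathrm dx\,\big[\mathsf B(R_\leqslant,C_\leqslant)-\mathsf B(R_<,C_<)\big](\psi+\tau\chi,\psi).$$

By (11) the integrand is a total derivative in $t$. Put $c=C(0,x)$. Using also the symmetry between the two vertices, we find that the expression is the derivative in the direction $\chi$ of

$$\frac14\int\mathrm dx\,\big[\mathsf B(c_\leqslant,c_\leqslant)-\mathsf B(c_<,c_<)\big](\psi,\psi). \tag{20}$$

*The static graph.* The part of $\frac12Q(\psi+\psi')^2$ that is quadratic in $\psi'$ is $\frac12\psi'^{\rm T}M\psi'$, with $M=QJ+J\psi\psi^{\rm T}J$. Wick's rule gives $\mathsf B(c,c)(\psi,\psi)=\operatorname{tr}(McMc^{\rm T})$.

We have $c_\leqslant=-J\sum_j\gamma_ju_j(x)$, where

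$$\hat u_j(p)=\frac{ip_j}{p^2}\,\phi(p^2),\qquad\phi(y)=y\int_0^\infty\Phi(s)e^{-sy}\,\mathrm ds.$$

For $c_<$, replace $\phi(p^2)$ by $\phi(L^2p^2)$. Since $\phi(0)=1$ and $\phi(\infty)=0$, the formulas of Plancherel and Frullani show that the difference of the two products $u_iu_j$ has integral $\frac12\delta_{ij}I$, with

$$I=\int\frac{\mathrm dp}{(2\pi)^2}\,\frac{\phi(p^2)^2-\phi(L^2p^2)^2}{p^2}=\frac{\log L}{2\pi}.$$

Now $MJ=-(Q+J\psi\psi^{\rm T})$, $\operatorname{tr}(J\psi\psi^{\rm T})=-2Q$ and $\psi^{\rm T}\gamma_jJ\psi=0$. Hence, for each $j$,

$$\operatorname{tr}(MJ\gamma_jMJ\gamma_j)=2nQ^2-4Q^2.$$

So (20) equals $\frac14\cdot\frac I2\cdot2(2n-4)Q^2=(n-2)I\cdot\frac12Q^2$. The limit of $b_k$ is therefore $(n-2)I=b$. $\square$
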